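\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\uL}{\underline L}
\newcommand{\vs}{\varsigma}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Implosions Above the Regularity Threshold]{Instability and Stability of Euler Implosions Above the Regularity Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cicortas, Rodnianski and Sandine showed that self-similar implosions form shocks under perturbations which are small below a regularity threshold. We treat perturbations which are small in $C^\infty$. For $d=2,3$ and $1<\gamma<1+\frac2d$, we prove that every smooth implosion with nearly critical similarity exponent is unstable to shock formation under such perturbations. For every $\gamma>1$ and all large $d$, we construct a smooth implosion which is stable, in a neighborhood of its backward sonic cone, under perturbations with spherical symmetry or with a suitable finite symmetry group. In these classes the implosion censorship conjecture for strong solutions is therefore false.
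\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study an ideal gas with adiabatic index $\gamma>1$ on $\R^{1+d}_{t,y}$, $d\geq2$. For smooth flows with density $\rho>0$, pressure $p>0$ and velocity $\xi$, the Euler equations are
\begin{equation}\label{eq:euler}
(\p_t+\xi\cdot\nabla)\rho+\rho\dv\xi=0,\quad
\rho(\p_t+\xi\cdot\nabla)\xi+\nabla p=0,\quad
(\p_t+\xi\cdot\nabla)p+\gamma p\dv\xi=0 .
\end{equation}
Two kinds of breakdown are known. When a shock forms, the gradient blows up and $(\rho,\xi,p)$ stays bounded. In an implosion, the fluid variables themselves blow up. Smooth self-similar implosions were found by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1}, and further ones in \cite{BCG,SWWZ}.

Cicortas, Rodnianski and Sandine \cite{CRS} attach to each of these a regularity threshold $A>1$. They construct smooth perturbations which tend to zero in $C^{\lfloor A\rfloor}$ and form a shock before the implosion time \cite[Theorem 3.13, Corollary 3.14]{CRS}. Their data cannot be small in $C^{\lfloor A\rfloor+1}$ \cite[Remark 3.15]{CRS}. This paper asks what happens above the threshold. We show that shock formation persists for the profiles of \cite{MRRS1} with $\gamma<1+\frac2d$ in dimensions two and three, and that there are other profiles for which it does not.

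\subsection{Causal Structure}
Signals travel at the sound speed $c=\sqrt{\gamma p/\rho}$ relative to the fluid. All our statements concern classical solutions in the domain of dependence of their data. We use the terminology of \cite{CRS}. An \emph{implosion} is a boundary point of such a development to which $(\rho,\xi,p)$ does not extend continuously. Its \emph{sonic cone} is the boundary of its causal past. It is \emph{classical} if the solution is classical in that past.

\subsection{Self-Similar Implosions}
A self-similar implosion concentrates on the scale $|y|\sim(-t)^\beta$, with $0<\beta<1$. For $\gamma<1+\frac2d$, the exponents of the smooth profiles of \cite{MRRS1} decrease to a critical value $\beta_+$, and $A\to\infty$ along the sequence.

\begin{theorem}[Rough version of Theorem \ref{thm:1}]\label{thm:1i}
Let $d\in\{2,3\}$ and $1<\gamma<1+\frac2d$. Consider a smooth self-similar implosion with $\beta$ close enough to $\beta_+$. There is a fixed radial $\Psi\in C_c^\infty$ such that, for every small $\epsilon>0$, adding $\epsilon\Psi$ to the data produces a shock before the implosion time.
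\end{theorem}

These perturbations tend to zero in every $C^k$ at once. The theorem applies to all but finitely many members of each sequence of \cite{MRRS1} in this range. It also applies to all but finitely many members of the sequence of \cite[Theorem 1.2]{BCG} for air, $d=3$ and $\gamma=7/5$.

One would like the same conclusion for every smooth implosion. The next result shows that this is false.

\begin{theorem}[Rough version of Theorem \ref{thm:2}]\label{thm:2i}
Let $\gamma>1$ and let $d$ be large. There is a smooth self-similar implosion, defined in a neighborhood of the closed interior of its sonic cone, with $A=\frac d2+O(1)$ and with the following property. Let $G\subset O(d)$ act irreducibly on $\R^d$. Every smooth $G$-invariant perturbation which is small in $H^k$, $k\geq\frac d2+O(\sqrt d)$, again forms a classical implosion, and no shock forms in or near its sonic cone.
\end{theorem}

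One may take $G=O(d)$, or the finite symmetry group of the cube. The perturbations may carry entropy and vorticity.

\subsection{Discussion of the Proof}
Both proofs find a limit in which the linearized equation can be solved exactly.

For Theorem \ref{thm:1i}, the surface gravity $\kappa$ of the sonic cone tends to zero as $\beta\to\beta_+$. In a layer of width $\kappa$ inside the cone, the mode equation becomes hypergeometric. This yields an exact smooth growing mode concentrated in the layer. Its slope reaches size one while its amplitude is still $O(\kappa)$, and a Riccati equation then forces a shock. The mode is an acoustic analogue of the zero-damped modes of nearly extremal black holes, for which see \cite{Jo}. That amplification along the cone drives the shock is the idea of \cite{CRS}. We control the nonlinear error by the doubled growth rate, as in \cite{GuS}. The use of repulsivity in commuted energy estimates comes from \cite{MRRS2,BCG}, and the Riccati variable is that of Lax \cite{La}.

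For Theorem \ref{thm:2i}, we let $d\to\infty$ in the variable $|y|^2/d$. The limit problem has an explicit profile with $\beta=\frac12$ and an explicit spectrum. In spaces of analytic functions, $1/d$ is a regular perturbation parameter. The step from modes to nonlinear stability follows the semigroup approach of \cite{Do,MRRS2}.

\subsection{Comparison with the Implosion Censorship Conjecture}
Part (1) of \cite[Conjecture 1.8]{CRS} asserts that generic regular data do not implode in classical evolution. The conjecture also asserts that every classical implosion can be removed by an arbitrarily small perturbation. Its authors single out isentropic spherically symmetric flow as the first case to consider.

\begin{corollary}\label{cor}
Let $\gamma$, $d$, $G$ and $k$ be as in Theorem \ref{thm:2}. Among smooth $G$-invariant data, in any topology at least as strong as $H^k_{\rm loc}$, a nonempty open set forms a classical implosion. The same holds among isentropic spherically symmetric data. In these classes both assertions fail for strong solutions.
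\end{corollary}

Several questions remain open. Theorem \ref{thm:1i} does not cover $\gamma\geq1+\frac2d$, or the profiles of \cite{BCG} with $3<A<4$; for those, \cite{CRS} is still the best result. Corollary \ref{cor} does not decide the conjecture in low dimensions or without symmetry (see Remark \ref{rem:m2}). Nor does it decide the conjecture for weak solutions. We make no claim about the flow far outside the sonic cone, where we expect earlier shocks.

\subsection{Other Implosion Results and their Stability}
Biasi \cite{Bi} observed numerically, for $A<8$, that global smooth profiles have smooth unstable modes which lead to shocks. Theorem \ref{thm:1i} proves this behavior in the regime of large $A$. He also found profiles which are smooth up to the cone but have no smooth continuation to infinity. The profile of Theorem \ref{thm:2i} is presumably of that kind.

The stable implosions of Chen, Shkoller and Vicol \cite{CSV} require the pressure to vanish at the center, so they are not open among data with $p>0$. The Guderley solution, whose radial stability is proved in \cite{Ci}, is not classical. In other models, Clark and Pimentel \cite{CP} use a formal large-dimension expansion for the gravitational collapse of a perfect fluid, and \cite{OA} constructs stable blow-up for a defocusing Schr\"odinger equation in dimension twelve. We do not use these results.

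\section{Formulations of the System}

\subsection{Self-Similar Renormalization}
Set
\[
n=d-1,\quad \alpha=\tfrac{\gamma-1}2,\quad \ell=\tfrac1\alpha,\quad \omega=2-\tfrac1\beta,\quad 2\sigma=d-\ell(1-\omega)-\omega,\quad \Lambda=\sigma+\omega .
\]
Let $\tau=-\beta\ln(-t)$, $z=y/(-t)^\beta$ and $Z=|z|$. Define $W=(U,C,\Theta)$ and $V$ by
\[
\big(\xi,\ (\gamma p)^{\alpha/\gamma},\ c\big)=\beta(-t)^{\beta-1}\,(U,\ C,\ \Theta C),\qquad V=z+U .
\]
Then $\rho=(\beta(-t)^{\beta-1}C)^\ell\Theta^{-2}$, and \eqref{eq:euler} becomes
\begin{equation}\label{eq:ss}
\begin{cases}
(\p_\tau+V\cdot\nabla+1-\omega)U+\ell\Theta^2C\nabla C=0,\\
(\p_\tau+V\cdot\nabla+1-\omega)C+\alpha C\dv U=0,\\
(\p_\tau+V\cdot\nabla)\Theta=0.
\end{cases}
\end{equation}
Isentropic flow is the case $\Theta=1$. Data are posed at $\tau=0$, that is, at $t=-1$.

We call a region $\{Z\leq R(\tau)\}$ \emph{outflow} if $\dot R\leq V\cdot z/Z-\Theta C$ on its lateral boundary. The system is symmetrizable hyperbolic, and we use its standard local theory \cite{Ma}. In an outflow region the solution is determined by its initial data, and boundary terms in energy estimates have the good sign. A smooth solution continues as long as it is bounded in $C^1$ and $C,\Theta$ are bounded below.

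A \emph{profile} is a radial, $\tau$-independent solution with $\Theta=1$ and $C>0$ which is smooth at the origin. We identify radial vector fields with their radial components and write $'=\p_Z$. With $v=V/Z$ and $\Xi=VC'/C$, a profile satisfies
\begin{equation}\label{eq:prof}
V'+nv+\ell\Xi=2\sigma+\omega,\qquad \ell(C^2-V^2)\frac{C'}C=Z\,\mathfrak p(v),
\end{equation}
where $\mathfrak p(v)=nv^2-2\sigma v+1-\omega$. The first equation says that $\dv(C^\ell V)=(2\sigma+\omega)C^\ell$. The \emph{sonic radius} is the first radius at which $V=C$, and the surface gravity $\kappa$ is the value of $V'-C'$ there. The profile is \emph{smooth} if it is $C^\infty$ up to and including the sonic radius.

\subsection{Linearized Equations}
Linearizing \eqref{eq:ss} at a profile, with perturbed variables $(U+u,\ C+\alpha\vs,\ 1+\theta)$, gives
\begin{equation}\label{eq:lin}
\begin{cases}
(\p_\tau+V\cdot\nabla+1-\omega)u+u\cdot\nabla U+\nabla(C\vs)+2\ell\theta C\nabla C=0,\\
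(\p_\tau+V\cdot\nabla-\Xi)\vs+\ell u\cdot\nabla C+C\dv u=0,\\
(\p_\tau+V\cdot\nabla)\theta=0.
\end{cases}
\end{equation}
If $\theta=0$ and
\begin{equation}\label{eq:pot}
u=\nabla\phi,\qquad C\vs=-(\p_\tau-\omega+V\cdot\nabla)\phi,
\end{equation}
then the first equation holds and the second becomes
\begin{equation}\label{eq:wave}
(\p_\tau+V\cdot\nabla)\big[C^{-2}(\p_\tau-\omega+V\cdot\nabla)\phi\big]=\Delta\phi+\ell\,\nabla\ln C\cdot\nabla\phi .
\end{equation}
For $\phi=e^{\lambda\tau}\varphi(Z)$, multiply by $Z^nC^\ell$ and use \eqref{eq:prof}. The result is
\begin{equation}\label{eq:mode}
(QD\varphi')'+2(\Lambda-\lambda)QV\varphi'=QP\varphi,
\end{equation}
\[
Q=Z^nC^{\ell-2},\qquad D=C^2-V^2,\qquad P=(\lambda-\omega)(\lambda-2\Xi).
\]
The Frobenius exponents at the sonic radius are $0$ and $(\Lambda-\lambda)/\kappa$. The threshold of \cite{CRS} is the nontrivial exponent of $(u,\vs)$ at $\lambda=0$, so $A=\Lambda/\kappa-1$.

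\subsection{Riemann Variables}
For radial isentropic solutions, let $a=U+\ell C$, $b=U-\ell C$, $L=\p_\tau+(V+C)\p_Z$ and $\uL=\p_\tau+(V-C)\p_Z$. Then
\begin{equation}\label{eq:ab}
La=-(1-\omega)a-nCU/Z,\qquad \uL b=-(1-\omega)b+nCU/Z .
\end{equation}
Put $E=\p_Z(V-C)=E_0+\frac{1+\alpha}2\p_Zb$. Differentiating the second equation gives
\begin{equation}\label{eq:ric0}
\tfrac{1+\alpha}2\,\uL\p_Zb=-(E-E_0)(E-E_1)+\tfrac{1+\alpha}2E_2,
\end{equation}
\[
E_0=1+\tfrac{1-\alpha}2\p_Za,\quad E_1=\omega-1+\frac{n(C-\alpha U)}{2Z},\quad E_2=\frac{n(C+\alpha U)}{2Z}\p_Za-\frac{nCU}{Z^2}.
\]

\subsection{The Critical Exponent}
In this subsection $\ell>d$, that is, $\gamma<1+\frac2d$. Let
\[
v_*=(1+\sqrt\ell)^{-1}<\tfrac12,\qquad 1/\beta_+=1+nv_*^2 .
\]
Stars denote values at $\beta=\beta_+$. There $\sigma_*=nv_*$, $\mathfrak p(v)=n(v-v_*)^2$, and
\begin{equation}\label{eq:Lam}
\Lambda_*=1+nv_*^2\sqrt\ell>1,\qquad (1+\ell)v_*-\Lambda_*=v_*^2\sqrt\ell\,(\ell-d)>0 .
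\end{equation}
The \emph{critical state} is the value of $(Z,a,b,\beta)$ with $Z=1$, $V=C=v_*$ and $\beta=\beta_+$. At this state $\uL Z=\uL b=0$. If also $\p_\tau a=0$, then \eqref{eq:ab} gives $\p_Za=\Lambda_*-1$, so that
\[
E_0=1+\tfrac{\ell-1}{2\ell}(\Lambda_*-1),\qquad E_1=\tfrac{\ell+1}{2\ell}(\Lambda_*-1),\qquad E_2=(\Lambda_*-1)E_0 .
\]
The right side of \eqref{eq:ric0} then equals $\Lambda_*E-E^2$. This has two consequences.

First, for a profile, $a'$ is a smooth function of the state by \eqref{eq:ab}. Hence
\begin{equation}\label{eq:E}
(C-V)E'=E^2-\Lambda_1E+\Lambda_0,
\end{equation}
where $\Lambda_1,\Lambda_0$ are smooth functions of the state which equal $\Lambda_*,0$ at the critical state.

Second, for a general solution, set
\[
\cY=C^{\frac{1-\ell}2}\p_Zb+J(a,b)/Z,\qquad \p_aJ=\tfrac n4C^{-\frac{1+\ell}2}(C+\alpha U).
\]
Since $\uL a=La-2C\p_Za$, the terms containing $\p_Za$ cancel in $\uL\cY$. So $\uL\cY$ is a quadratic polynomial in $\cY$ whose coefficients are smooth functions of the state. At the critical state we may evaluate it with $\p_Za=\Lambda_*-1$, for which $\uL a=0$. There it reads
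\begin{equation}\label{eq:ric}
\uL\cY=\Lambda_*(\cY-\cY_*)-\mathfrak c\,(\cY-\cY_*)^2,\qquad \mathfrak c>0,
\end{equation}
where $\cY_*$ is the value which corresponds to $E=0$.

We quote one result. It combines the lemmas on the general structure of profiles and on repulsivity inside the light cone in \cite[Section 1]{MRRS1}. In the notation there, $r=1/\beta$, $v=1-w$, $V'=1-w-w'$ and $C'=F$.

\begin{proposition}[\cite{MRRS1}]\label{prop:mrrs}
Let $d\in\{2,3\}$ and $\ell>d$, and let $\beta-\beta_+>0$ be small. The profile is unique up to scaling and has a finite sonic radius. At that radius $v$ equals the larger root $v_+$ of $\mathfrak p$. Moreover $V'>|C'|$ up to and including the sonic radius.
\end{proposition}

\section{Main Theorems}

\subsection{Shock Formation from Perturbations Small in $C^\infty$}

\begin{theorem}\label{thm:1}
Let $d\in\{2,3\}$ and $1<\gamma<1+\frac2d$. There is $\beta_0>\beta_+$ with the following property. Let $(U,C)$ be a smooth profile with $\beta_+<\beta<\beta_0$, scaled to have sonic radius $1$. Then there is a radial $\Psi\in C_c^\infty(\R^d)$ such that, for all small $\epsilon>0$, the isentropic solution $(\tilde U,\tilde C)$ with data $(U,C)+\epsilon\Psi$ satisfies the following.
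\begin{enumerate}
\item[(a)] There are $\tau_S<\infty$ and an ingoing characteristic $Z=R(\tau)$, with $R(0)<1$, such that the solution is smooth in $\{0\leq\tau<\tau_S,\ Z\leq R(\tau)\}$.
\item[(b)] In this region $\tilde U$, $\tilde C$ and $1/\tilde C$ are bounded. The gradient is unbounded as $\tau\to\tau_S$, but it stays bounded for $Z\leq\frac34$.
\end{enumerate}
\end{theorem}

Consider any sequence of smooth profiles with $\beta\downarrow\beta_+$. It suffices to prove the conclusion for all late members of some subsequence. Throughout this subsection, $o(1)$ refers to this sequence, and implicit constants are uniform along it. The letter $\delta$ denotes small positive constants of the same kind. We write $s=1-Z$.

\begin{lemma}\label{lem:bg}
Along a subsequence, the profiles converge in $C^k(\{Z\leq1\})$ for every $k$. Moreover $0<\kappa\to0$ and $\frac12(C-V)''(1)\to q>0$. On $[0,1]$,
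\[
C\simeq1,\qquad 0\leq C'\leq V'\leq1,\qquad C-V\simeq s(\kappa+s),\qquad C-V\leq s,\qquad 0\leq\Xi\leq\frac{\Lambda_*+o(1)}{1+\ell}.
\]
\end{lemma}

\begin{proof}
\emph{Lipschitz bounds.} Let $v_0=v(0)=(2\sigma+\omega)/d$. Its limit is $1-\frac nd(1-v_*)^2$, so $v_+<v_0<1$. By \eqref{eq:prof},
\begin{equation}\label{eq:v}
Zv'=d(v_0-v)-\ell\Xi,\qquad \ell\Xi=\frac{v\,\mathfrak p(v)}{(C/Z)^2-v^2}.
\end{equation}
If $v=v_+$ at some $Z<1$, then $v'>0$ there. So $v$ cannot descend to $v_+$, and $v>v_+$ and $C'>0$ on $(0,1)$. Thus $0\leq\Xi\leq C'\leq V'$, and
\[
(1+\ell)\Xi\leq V'+\ell\Xi\leq2\sigma+\omega-nv_+=\Lambda_*+o(1).
\]
By \eqref{eq:Lam}, $ZC'/C=\Xi/v\leq1-\delta$. Hence $C/Z$ is strictly decreasing, and $C/Z\geq v_+Z^{-\delta}$.

It follows from \eqref{eq:v} that $(Zv')'<0$ at each zero of $v'$ in $(0,1)$. If $v'$ were positive at some point, it would be positive from the origin to that point. Then $v>v_0$ there, which contradicts \eqref{eq:v}. So $V'\leq v\leq v_0<1$.

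Consequently $0<E<1$ and $C-V\leq s$. At a fixed small radius $Z_1$ we have $C-V\geq Z_1$. Since $C-V$ decreases and $C$ increases, $Z_1\leq C\leq v_+$ everywhere.

\emph{The sonic region.} The state is within $O(s)+o(1)$ of the critical state. Since $E<1<\Lambda_*$, equation \eqref{eq:E} gives, for small $s$,
\[
(C-V)E'\leq-\delta E+O(s)+o(1).
\]
As $C-V\leq s$, the function $Ks^{\delta/2}+o(1)$ is a barrier for large $K$. Therefore $E\lesssim s^{\delta/2}+o(1)$, and $\kappa=E(1)\to0$.

The first equation of \eqref{eq:prof} now gives $V'=\Lambda_*/(1+\ell)+O(s^{\delta/2})+o(1)$. By \eqref{eq:Lam}, $Zv'=V'-v\leq-\delta$ for small $s$. So $\mathfrak p(v)\geq n(v-v_+)^2\gtrsim s^2$. The second equation of \eqref{eq:prof} then gives $C-V\gtrsim s^2$ for small $s$. By monotonicity, this bound holds on $[0,1]$.

\emph{Higher derivatives.} Near the origin the profile is a convergent power series which depends continuously on $(C(0),\beta)$. Away from $Z=0,1$, the system \eqref{eq:prof} is uniformly regular. So all derivatives are bounded on $\{s\geq s'\}$, for each $s'>0$.

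Fix $k$, and choose $s'$ so that $\Lambda_1-(k+2)E\geq\frac12$ for $s\leq s'$. Suppose $E,\dots,E^{(m-1)}$ are bounded, where $1\leq m\leq k$. Differentiating \eqref{eq:E} gives
\[
(C-V)(E^{(m)})'=-\big(\Lambda_1-(m+2)E\big)E^{(m)}+O(1).
\]
So $|E^{(m)}|$ cannot grow beyond a fixed constant as $Z$ increases from $1-s'$ to $1$. Together with \eqref{eq:ab}, this gives uniform $C^k$ bounds, and a diagonal subsequence converges. The limit satisfies $C-V\gtrsim s^2$ and has $\kappa=0$, so $q>0$. Taylor's formula gives $C-V\simeq s(\kappa+s)$.
\end{proof}

\begin{lemma}\label{lem:mode}
For late members of the subsequence, \eqref{eq:lin} has a radial solution $(u,\vs)=e^{\lambda\tau}\psi$, $\theta=0$, with $\lambda=\Lambda_*+o(1)$. The function $\psi=(\psi_u,\psi_\vs)$ is $C^\infty$ on $\{Z\leq1\}$ and satisfies
\begin{equation}\label{eq:psi}
|(\kappa\nabla)^m\psi|\lesssim(1+s/\kappa)^{-2}\quad(m\leq5),\qquad \kappa\p_Z(\psi_u-\psi_\vs)\big|_{s=\kappa/q}\leq-\delta .
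\end{equation}
\end{lemma}

\begin{proof}
Take $\lambda=\Lambda-j\kappa$ in \eqref{eq:mode}, with $j$ in a fixed compact subset of $[\frac12,\infty)$. Since $\ell>1$, Lemma \ref{lem:bg} gives $P\simeq1$. Let $P_*$ be the limit of $P(1)$, and define $h>1$ by $h(h-1)=P_*/(2v_*q)$. From now on $|j-h|\leq\frac12$.

\emph{Concentration.} Let $\varphi$ be the solution of \eqref{eq:mode} which is smooth and positive at the origin. Since $P>0$, we have $\varphi>0$ and $\varphi'\geq0$. The exponents at $Z=1$ are $0$ and $j>0$. So $\varphi$ has a finite limit there, and $D\varphi'\to0$. Normalize $\varphi(1)=1$. Integrating \eqref{eq:mode} gives
\[
QD\varphi'(Z)\leq\int_0^ZQP\varphi\leq\int_0^1QP\varphi=2j\kappa\int_0^1QV\varphi'\lesssim\kappa .
\]
By monotonicity, $\varphi\lesssim\kappa/s$. Also $\varphi'\lesssim\kappa/s^2$ for $Z\geq\frac14$. We obtain higher derivatives by differentiating \eqref{eq:mode}, and by interior elliptic estimates near the origin. Thus
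\begin{equation}\label{eq:outer}
|\nabla^m\varphi|\lesssim_m\kappa s^{-1-m}\qquad\text{for }s\geq\kappa/q .
\end{equation}

\emph{The layer.} In the variable $x=qs/\kappa$, equation \eqref{eq:mode} takes the form
\begin{equation}\label{eq:inner}
x\varphi_{xx}+(1-j+x\mathfrak a)\varphi_x+\mathfrak b\varphi=0 .
\end{equation}
By Lemma \ref{lem:bg}, $(C-V)/(\kappa s)\to1+x$. So $\mathfrak a,\mathfrak b$ converge in $C^\infty_{\rm loc}[0,\infty)$, and the limit equation is
\begin{equation}\label{eq:hyp}
\big(x(1+x)\varphi_x\big)_x-j\varphi_x=h(h-1)\varphi .
\end{equation}
Differentiating \eqref{eq:inner} $m$ times gives, on $(0,1]$,
\begin{equation}\label{eq:diff}
\Big|\big(x^{m+1-j}e^{O(x)}\,\p_x^{m+1}\varphi\big)_x\Big|\lesssim x^{m-j}\sum_{l\leq m}|\p_x^l\varphi| ,
\end{equation}
where $e^{O(x)}$ is a smooth integrating factor. We start from $0\leq\varphi\leq1$ and integrate from $x=1$. By induction on $m$,
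\begin{equation}\label{eq:rough}
|\p_x^m\varphi|\lesssim_m1+x^{j-m-1/4}\qquad\text{on }(0,1].
\end{equation}
In particular the functions $\varphi$ are equicontinuous at $x=0$.

Solutions of \eqref{eq:hyp} behave like $x^{-h}$ or $x^{h-1}$ at infinity. Hence $\varphi$ converges, uniformly in $j$, to the only bounded solution with value $1$ at $x=0$. This is
\[
\varphi_*=\frac{\Gamma(h)\Gamma(h+j)}{\Gamma(2h)\Gamma(j)}\,x^{-h}\,{}_2F_1(h,h+j;2h;-1/x).
\]

\emph{Choice of $j$.} Fix an integer $N\geq\max(7,h+2)$. For $m=N-1$, the right side of \eqref{eq:diff} is $O(x^{-1/4})$ by \eqref{eq:rough}. So the limit
\[
I(j)=\lim_{x\to0}x^{N-j}\p_x^N\varphi
\]
exists. By dominated convergence, it is continuous in $j$ and converges uniformly to the same quantity $I_*(j)$ for $\varphi_*$.

For $j\notin\mathbb Z$, the connection formula for ${}_2F_1$ shows that the coefficient of $x^j$ in $\varphi_*$ is $\Gamma(h+j)\Gamma(-j)/(\Gamma(j)\Gamma(h-j))$. Therefore
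\[
I_*(j)=(-1)^N\frac{\Gamma(h+j)\Gamma(N-j)}{\Gamma(j)\Gamma(h-j)},
\]
and by continuity this holds for integer $j$ too. On $|j-h|\leq\frac12$, this function vanishes only at $j=h$, where it changes sign. So $I$ has a zero $j=h+o(1)$, which we now fix.

\emph{Smoothness.} Since $I(j)=0$, we can integrate \eqref{eq:diff} with $m=N-1$ from $x=0$. This bounds $\p_x^N\varphi$ by weighted averages of lower derivatives, and so improves the power of $x$ in \eqref{eq:rough} by at least $\frac34$. After finitely many repetitions, $\varphi$ is uniformly bounded in $C^N[0,1]$.

Now let $m\geq N$, and suppose $\p_x^m\varphi$ is bounded. The equation gives $x\p_x^{m+1}\varphi=O(1)$. So \eqref{eq:diff} can again be integrated from $0$, and $\p_x^{m+1}\varphi$ is bounded. Hence $\varphi$ is $C^\infty$.

Define $e^{\lambda\tau}\psi$ by \eqref{eq:pot} with $\phi=-\kappa e^{\lambda\tau}\varphi$. The first bound in \eqref{eq:psi} follows from \eqref{eq:outer} and the $C^N$ bound. For $j=h$ we have $\varphi_*=(1+x)^{-h}$. So $\kappa\p_Z(\psi_u-\psi_\vs)\to-2q^2\p_x^2\varphi_*<0$, which gives the second bound.
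\end{proof}

We extend $\kappa(\psi_u,\alpha\psi_\vs)$ to a radial function $\Psi\in C_c^\infty$. The extension plays no role. Write the perturbed solution as
\[
(\tilde U,\tilde C)=(U+\kappa f_u,\ C+\alpha\kappa f_\vs),\qquad f=\varepsilon\psi+g,\qquad \varepsilon=\epsilon e^{\lambda\tau}.
\]
Then $g=0$ at $\tau=0$. Let $\cD(u,\vs)=(\nabla\vs,\dv u)$. On a ball $\Omega=\{s\geq s_b\}$ with $0\leq s_b\leq\frac14$, define
\[
\|g\|^2=\frac1\kappa\sum_{m\leq4}\int_\Omega w^2|(\kappa\cD)^mg|^2C^\ell\,dz,\qquad w=\Big(1+\frac{\min(s,s_0)}\kappa\Big)^{5/4}.
\]
Here $s_0$ is a small constant, fixed in the next lemma. By \eqref{eq:psi}, $\|\psi\|\lesssim1$.

For radial $g$, replacing $\cD$ by $\nabla$ gives an equivalent norm. Near the origin this is the elliptic estimate for curl-free fields. Elsewhere $\cD$ is $\p_Z$, up to exchanging components and bounded terms.

We apply Sobolev's inequality at scale $\kappa$, in one dimension for $Z\geq\frac12$ and in $d$ dimensions for $Z\leq\frac12$. The resulting constants are $O(w^{-1})$ and $O(\kappa^{5/4-(d-1)/2})$. Since $d\leq3$,
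\begin{equation}\label{eq:sob}
\sup_\Omega|(\kappa\nabla)^mg|\lesssim\mathfrak e\|g\|\quad(m\leq2),\qquad \mathfrak e=(1+s_b/\kappa)^{-1/4}.
\end{equation}

\begin{lemma}\label{lem:energy}
Suppose that $\{s\geq s_b(\tau)\}$ is outflow for the perturbed solution, and that $\mathfrak e(\|g\|+\varepsilon)\leq1$. Then
\[
\frac d{d\tau}\|g\|\leq\big(\Lambda_*+\tfrac34\big)\|g\|+O(\mathfrak e)(\|g\|+\varepsilon)^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ss} and \eqref{eq:lin},
\[
\p_\tau g+\tilde V\p_Zg+\tilde C\cD g+Mg=-\kappa\varepsilon(f_u\p_Z+\alpha f_\vs\cD)\psi,\qquad
M=\begin{pmatrix}V'-\omega&C'\\ \ell C'&-\Xi\end{pmatrix}.
\]
Let $M^\sharp$ be $M$ with both its rows and its columns exchanged. On radial pairs, modulo zeroth order operators with uniformly smooth coefficients,
\[
[\cD,\,V\p_Z+C\cD]\equiv\mathcal B\cD,\qquad \cD M\equiv M^\sharp\cD,\qquad \cD\mathcal B\equiv\mathcal B\cD,\qquad
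\mathcal B=\begin{pmatrix}V'&C'\\C'&V'\end{pmatrix}.
\]
For example, $\dv(Vu')=V(\dv u)'+V'\dv u+\frac nZ(v-V')u$. By Lemma \ref{lem:bg}, $\mathcal B\geq0$. So $g_m=(\kappa\cD)^mg$ solves
\[
\p_\tau g_m+\tilde V\p_Zg_m+\tilde C\cD g_m+(M_m+m\mathcal B)g_m=\mathcal R_m,\qquad M_m\in\{M,M^\sharp\}.
\]

The linear terms in $\mathcal R_m$ carry a spare factor $\kappa$. The quadratic terms are of two types. The first is $(\kappa\nabla)^lf\,(\kappa\nabla)^{l'}g$, with $l,l'\leq4$ and $l+l'\leq5$. The second is $\varepsilon(\kappa\nabla)^lf\,(\kappa\nabla)^{l'}\psi$, with $l\leq4$ and $l'\leq5$. By \eqref{eq:psi} and \eqref{eq:sob}, the weighted $L^2$ norm of $\mathcal R_m$ is $O(\kappa)\|g\|+O(\mathfrak e)(\|g\|+\varepsilon)^2$.

Multiply by $w^2C^\ell g_m$ and integrate, writing $g_m=(u_m,\vs_m)$. The off-diagonal entries of $M_m$ add up to $(1+\ell)C'$. So they combine with $C\cD$ to form $\dv(C^{\ell+1}u_m\vs_m)$. Since $\dv(C^\ell V)=(2\sigma+\omega)C^\ell$, the transport and diagonal terms contribute a growth rate of at most
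\[
\sigma+\tfrac\omega2+\max(\omega-V',\Xi)\leq\Lambda+\tfrac12 .
\]
Here we used $0<\omega<1$ and $\Xi<\frac12$. The differences $\tilde V-V$ and $\tilde C-C$ add $O(\mathfrak e)(\|g\|+\varepsilon)$ to the rate. The boundary term has the good sign.

Finally, $\p_Zw^2\leq0$ multiplies the flux $\tilde V|g_m|^2+2\tilde Cu_m\vs_m$, which is at least $(\tilde V-\tilde C)|g_m|^2$. On $s<s_0$, this adds at most
\[
\frac54\,\frac{\tilde C-\tilde V}{\kappa+s}\leq O(s_0)+O(\mathfrak e)(\|g\|+\varepsilon)
\]
to the rate. We fix $s_0$ so that the term $O(s_0)$ is at most $\frac18$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We choose constants $K,\varepsilon_1,T,s_1$ in this order, and then take a late member of the sequence. Let $0<\epsilon\leq\varepsilon_1$, and define $\tau_1$ by $\varepsilon(\tau_1)=\varepsilon_1$.

\emph{Amplification.} On $[0,\tau_1]$ take $s_b=K\kappa\varepsilon$, and assume $\|g\|\leq\varepsilon$ as a bootstrap. On the boundary, $\tilde C-\tilde V\leq s_b+O(\kappa\varepsilon)$, while $\dot s_b=\lambda s_b$. Since $\Lambda_*>1$, the region is outflow for large $K$.

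We have $2\lambda-\Lambda_*-\frac34\geq\frac15$. So Lemma \ref{lem:energy} gives $\|g\|\lesssim\varepsilon^2$, with a constant independent of $\epsilon$. This closes the bootstrap if $\varepsilon_1$ is small. We also require $K\varepsilon_1<1/q$.

At the point $\tau=\tau_1$, $s=\kappa/q$, the bounds \eqref{eq:psi} and \eqref{eq:sob} give
\[
\p_Z\tilde b-b'=\kappa\p_Z(f_u-f_\vs)\leq-\delta\varepsilon_1+O(\varepsilon_1^2).
\]
At this point the background has $E=o(1)$, and the state is within $o(1)$ of the critical state. So for small $\varepsilon_1$ the perturbed solution satisfies, with a new $\delta$,
\begin{equation}\label{eq:start}
\cY-\cY_*\leq-\delta\varepsilon_1 .
\end{equation}
Let $Z=R(\tau)$ be the ingoing characteristic through this point. Traced backward, it remains in the outflow region, so $R(0)<1$. Let $\tau_S>\tau_1$ be the maximal time of smooth existence in $\{Z\leq R(\tau)\}$. Choose $T$ so that every solution of \eqref{eq:ric} obeying \eqref{eq:start} blows up within time $T-1$.

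\emph{Away from the cone.} On $[\tau_1,\tau_1+T]$ take $s_b=s_1e^{\lambda(\tau-\tau_1)}$, with $s_1$ small and fixed. Now $\mathfrak e=o(1)$. By Lemma \ref{lem:energy} and a bootstrap, the region $\{s\geq s_b\}$ is strictly outflow and $\|g\|=O_T(1)$. So the solution exists there, and it differs from the profile by $o(1)$ in $C^1$.

\emph{Near the cone.} Let $\mathcal Z$ be the region $1-s_b\leq Z\leq R(\tau)$, $\tau_1\leq\tau<\min(\tau_S,\tau_1+T)$. Its past boundary consists of its parts on $\tau=\tau_1$ and on $s=s_b$. There the state is within $O_T(s_1)$ of the critical state.

Let $m_1(\tau)$ and $m_2(\tau)$ be the suprema of $|Z-1|+|\tilde b-b_*|$ and of $|\tilde a-a_*|$ over $\mathcal Z$ up to time $\tau$. Assume as a bootstrap that they are small. Each point of $\mathcal Z$ is joined to the past boundary by an outgoing characteristic of duration $O(m_1)$. So \eqref{eq:ab} gives $m_2\lesssim m_1+O_T(s_1)$.

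Each point is also joined to the past boundary by an ingoing characteristic. Along it, $\uL Z$ and $\uL\tilde b$ are $O(m_1+m_2)+o(1)$, since both vanish at the critical state. Gr\"onwall's inequality gives $m_1+m_2=O_T(s_1)$, which closes the bootstrap.

\emph{Blow-up.} Along $Z=R(\tau)$, the function $\cY$ solves a Riccati equation whose coefficients are within $O_T(s_1)$ of those of \eqref{eq:ric}. Pass to the variable $1/(\cY-\cY_*)$ and use continuous dependence. For small $s_1$, \eqref{eq:start} forces blow-up before $\tau_1+T$. Hence $\tau_S\leq\tau_1+T$.

We have shown that $\tilde U$, $\tilde C$ and $1/\tilde C$ are bounded, and that the gradient is bounded for $Z\leq\frac34$. By the continuation criterion, the gradient is unbounded as $\tau\to\tau_S$.
\end{proof}

\subsection{A Stable Implosion in High Dimensions}
Fix $\gamma>1$. Let $c_0=2/\sqrt\ell$ and $B_r=\{Z\leq rc_0\}$. In this subsection, constants in $O(\cdot)$ depend only on $\gamma$. We say that $W$ is $G$-invariant if $U$ is equivariant and $C,\Theta$ are invariant.

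\begin{theorem}\label{thm:2}
There are $d_0$ and $K$, depending only on $\gamma$, such that the following holds for $d\geq d_0$.
\begin{enumerate}
\item[(a)] There is a profile $\bar W$, analytic on $B_3$, with sonic radius $c_0+O(d^{-1})$ and
\[
\beta=\frac12+\frac{3\ell+4}{4d}+O(d^{-2}),\qquad A=\frac d2+O(1).
\]
\item[(b)] Let $G\subset O(d)$ act irreducibly on $\R^d$, and let $k\geq\frac d2+K\sqrt d$ be an integer. Consider smooth $G$-invariant data for \eqref{eq:ss} which are close enough to $\bar W$ in $H^k(B_3)$. Then there is $T$ near $0$ such that the solution of \eqref{eq:euler} is smooth in
\[
\mathcal A=\big\{-1\leq t<T,\ |y|\leq\tfrac32c_0(T-t)^\beta\big\}.
\]
This region is strictly outflow, and $\rho\simeq(T-t)^{-\ell(1-\beta)}$ in it. In self-similar variables centered at $(T,0)$, the solution converges exponentially to a rescaling of $\bar W$.
\end{enumerate}
\end{theorem}

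From now on $\epsilon=1/d$, $\zeta=\frac12\ell\epsilon Z^2$, $\vartheta=\zeta\p_\zeta$, and primes denote $\p_\zeta$. Let $X^m_R$ be the Banach algebra of series $\sum f_i\zeta^i$ with norm $\sum(1+i)^m|f_i|R^i$. The ball $B_3$ corresponds to $0\leq\zeta\leq18\epsilon$.

\begin{proof}[Proof of Theorem \ref{thm:2}(a)]
We look for $U=-\nabla F(\zeta)$ with $F(0)=0$, and set $H=\frac\ell2C^2$ with $H(0)=2$. Then $V=vz$ with $v=1-\epsilon\ell F'$. The stationary equations \eqref{eq:ss} become
\begin{equation}\label{eq:F}
H=2-\omega F+2\zeta F'-\epsilon\ell\zeta F'^2,\qquad 1-\omega+v\frac{\vartheta H}H-F'-2\epsilon\zeta F''=0 .
\end{equation}
At $\epsilon=\omega=0$ they are solved by
\[
F_0=-\ln(1-\zeta),\qquad H_0=\frac2{1-\zeta}.
\]
Near this solution, the left side of the second equation is an analytic map of $(F,\omega,\epsilon)\in X^2_{1/2}\times\R^2$ into $X^0_{1/2}$. Its derivative there is
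\[
\mathcal L\dot F-\dot\omega\,\mathcal R-\dot\epsilon\,\big(2+\tfrac32\ell\big)\frac\zeta{(1-\zeta)^2},
\]
\[
\mathcal L=\vartheta(1-\zeta)\vartheta-\p_\zeta,\qquad \mathcal R=1+\tfrac12\vartheta\big[(1-\zeta)F_0\big]=1+\frac\zeta2-\frac12\sum_{i\geq2}\frac{\zeta^i}{i-1}.
\]

The operator $\mathcal L$ is a compact perturbation of $(1-\zeta)(1+\vartheta)^2$, so it is Fredholm of index zero. We have
\[
\mathcal L\zeta^i=-i\zeta^{i-1}+i^2\zeta^i-i(i+1)\zeta^{i+1}.
\]
This shows that the kernel consists of the constants. It also shows that the functional $\mathfrak l(f)=\sum_i\frac{i-1}{i!}f_i$ annihilates the range. Summing the series gives
\[
\mathfrak l(\mathcal R)=-\frac e2,\qquad \mathfrak l\Big(\frac\zeta{(1-\zeta)^2}\Big)=e .
\]
So $(\dot F,\dot\omega)\mapsto\mathcal L\dot F-\dot\omega\mathcal R$ is an isomorphism on $\{\dot F(0)=0\}$. The implicit function theorem gives a solution, analytic in $\epsilon$, with
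\[
F=F_0+O(\epsilon),\qquad \omega=(3\ell+4)\epsilon+O(\epsilon^2)>0 .
\]
On $B_3$ we therefore have, in operator norm,
\begin{equation}\label{eq:flat}
\nabla V=\mathrm{Id}+O(\epsilon),\qquad C=c_0+O(\epsilon),\qquad \nabla C=O(\epsilon).
\end{equation}
This locates the sonic radius and gives $\kappa=1+O(\epsilon)$. Finally $A=\Lambda/\kappa-1=\frac d2+O(1)$.
\end{proof}

Call a solution \emph{non-decaying} if it is a finite sum of terms $\tau^le^{\lambda\tau}f(z)$, with $\re\lambda\geq0$ and $f$ smooth on $B_2$.

\begin{lemma}\label{lem:spec}
Let $d$ be large, and let $Y\neq0$ be a homogeneous harmonic polynomial of degree $m$. Consider the space of non-decaying solutions of \eqref{eq:wave} which are $Y$ times a radial function. It is trivial if $m\geq3$, and it has dimension at most $3$ if $m=0$.
\end{lemma}

\begin{proof}
Let $\mathcal K=m+2\vartheta$ and $\mu=\lambda+m$. For $\phi=e^{\lambda\tau}Yf(\zeta)$, equation \eqref{eq:wave} reads $\cN f=0$, where
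\[
\cN f=(\lambda+v\mathcal K)\Big[\frac1H(\lambda-\omega+v\mathcal K)f\Big]-2(1+2m\epsilon)f'-4\epsilon\zeta f''-\epsilon\ell\frac{H'}H\mathcal Kf .
\]
Solutions with powers of $\tau$ correspond to Jordan chains of the analytic family $\mu\mapsto\cN$.

\emph{Analyticity.} The coefficient of $f''$ is $4\zeta(v^2\zeta/H-\epsilon)$. By Rouch\'e's theorem, its only zeros in $|\zeta|<\frac13$ are the simple zeros $0$ and $\zeta_s=2\epsilon+O(\epsilon^2)$. Both are regular singular points, and both lie in the interval $[0,8\epsilon]$ which corresponds to $B_2$.

At a regular singular point, a smooth solution with analytic right side is analytic. So each member of a smooth Jordan chain is analytic near $[0,\zeta_s]$. It then continues to the disc $|\zeta|<\frac13$, which contains no other singular point. We may therefore regard $\cN$ as an operator $X^2_{1/4}\to X^0_{1/4}$. For small $\epsilon$ and bounded $m,\mu$ it is Fredholm of index zero.

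\emph{Large $\mu$.} Let $|f|_l=\sum_i(1+|\mu|+i)^l|f_i|4^{-i}$. If $\re\lambda\geq0$, then $m\leq|\mu|$, and
\[
\big|H\cN f-(\mu+2\vartheta)^2f\big|_0\leq O(\epsilon)|f|_2+O(1)|f|_1\leq O\big(\epsilon+|\mu|^{-1}\big)|f|_2 .
\]
For $|\mu|\geq1$ we also have $|f|_2\leq O(1)|(\mu+2\vartheta)^2f|_0$. Hence there is $\mu_0$, independent of $d$ and $m$, such that $\cN$ is injective when $\re\lambda\geq0$ and $|\mu|\geq\mu_0$.

\emph{Bounded $\mu$.} Now $m\leq\mu_0$. As $\epsilon\to0$, the operator $\cN$ converges in norm, locally uniformly in $\mu$, to
\[
\cN_0=2\big[(\nu+\vartheta)(1-\zeta)(\nu+\vartheta)-\p_\zeta\big],\qquad \nu=\mu/2 .
\]
Substitute $f=(1-\zeta)^{-\nu}g(\eta)$ with $\eta=\zeta/(1-\zeta)$. Then
\[
\cN_0f=2(1-\zeta)^{-\nu-1}\big[(\nu+\eta\p_\eta)(\nu-1+\eta\p_\eta)-\p_\eta\big]g .
\]
So $\cN_0f=0$ says that the Taylor coefficients of $g$ are
\begin{equation}\label{eq:rec}
g_i=\frac{g_0}{i!}\prod_{l<i}(\nu+l)(\nu+l-1).
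\end{equation}
In particular, the kernel has dimension at most one.

A Jordan chain of length $r$ at $\nu_0$ gives an analytic family $g(\nu)$, with $g_0(\nu_0)\neq0$, which satisfies \eqref{eq:rec} modulo $(\nu-\nu_0)^r$. Suppose that $r$ exceeds the order to which the product vanishes at $\nu_0$ for large $i$. Then the leading Taylor coefficient of $g_i$ in $\nu-\nu_0$ grows like $i!$ times a power of $i$. This contradicts analyticity at $\eta=0$.

In $\re\nu>-1$, the product vanishes only at $\nu=1$, to first order, and at $\nu=0$, to second order. So in $\re\mu>-2$ the characteristic values of $\cN_0$ are $\mu=2$ and $\mu=0$, and their total multiplicity is at most $3$.

By the operator version of Rouch\'e's theorem \cite{GS}, the total multiplicity of an analytic Fredholm family inside a contour is unchanged by small perturbations. So for large $d$, the characteristic values of $\cN$ with $\re\mu\geq-1$ and $|\mu|\leq\mu_0$ are close to $0$ or $2$, and have total multiplicity at most $3$. If $m\geq3$ and $\re\lambda\geq0$, then $\re\mu\geq3$, so there are none.
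\end{proof}

The Euler equations are invariant, up to rescaling time, under the three-parameter group
\[
(\fg W)(z)=\big(\fg_1U,\ \fg_1\fg_3^{-1}C,\ \fg_3\Theta\big)(\fg_2z).
\]
Let $\cE$ be the tangent space at $\bar W$ to its orbit. As variations of $(U,C,\Theta)$, it is spanned by
\[
(1-\omega+z\cdot\nabla)(U,C,0),\qquad (1-z\cdot\nabla)(U,C,0),\qquad (0,-C,1).
\]
These are independent eigenfunctions of \eqref{eq:lin}, with eigenvalues $1/\beta$, $0$ and $0$. The first comes from translating the implosion time. The other two come from the elements with $\fg_1\fg_2=1$, which map $\bar W$ to stationary solutions.

\begin{lemma}\label{lem:decay}
Let $G$ act irreducibly, and let $k\geq\frac d2+K\sqrt d$ with $K$ large. Let $S(\tau)$ be the semigroup of \eqref{eq:lin} on the $G$-invariant part of $H^k(B_2)$. There is a bounded projection $\Pi$ onto $\cE$ which commutes with $S(\tau)$, and $S(\tau)(1-\Pi)$ decays exponentially.
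\end{lemma}

\begin{proof}
By \eqref{eq:flat}, $B_2$ is strictly outflow, so $S(\tau)$ is a well-defined strongly continuous semigroup. Let $f=(u,\vs,\theta)$, and apply the full tensor $\nabla^k$ to \eqref{eq:lin}. In the $L^2$ growth rate of $\nabla^kf$, the top order terms contribute as follows.
\begin{itemize}
\item The transport term gives $\frac12\dv V=\frac d2+O(1)$.
\item Its commutator gives $-k(1+O(\epsilon))$.
\item The commutators with $C$ give $O(k\epsilon\sqrt d)$, since $|\nabla^{k-1}\dv u|\leq\sqrt d\,|\nabla^ku|$.
\item The remaining terms give $O(1)$.
\end{itemize}
For large $K$ and $d$, the sum is at most $-3$. Interpolating the lower order terms, we get
\begin{equation}\label{eq:LY}
\frac d{d\tau}\|f\|_k^2\leq-2\|f\|_k^2+C_{k,d}\|f\|_{L^2}^2,\qquad \|f\|_k^2=\|\nabla^kf\|_{L^2}^2+\|f\|_{L^2}^2 .
\end{equation}

The semigroup is locally bounded on $L^2$, and $H^k\subset L^2$ is compact. So \eqref{eq:LY} and Hennion's theorem \cite{He} show that $S(\tau)$ has essential spectral radius at most $e^{-\tau}$. By \cite[Section V.3]{EN}, the space splits into two invariant subspaces. On one, $S(\tau)$ decays exponentially. The other, $\cE_k$, is finite dimensional and is spanned by the generalized eigenfunctions with $\re\lambda\geq0$.

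For $k'>k$, the projection onto $\cE_k$ maps the dense subspace $H^{k'}$ onto $\cE_{k'}$. Hence $\cE_k=\cE_{k'}$ consists of smooth functions. Clearly $\cE\subset\cE_k$, so it remains to show that $\dim\cE_k\leq3$.

Consider a solution in $\cE_k$. Any part of it which decays must vanish identically. By \eqref{eq:flat} and the transport equation for $\theta$, the gradient $\nabla\theta$ decays. So $\theta$ is constant. After subtracting a multiple of the third eigenfunction above, we may assume $\theta=0$.

The vorticity two-form $\varpi=du$ then solves $\p_\tau\varpi+\mathcal L_V\varpi=\omega\varpi$, where $\mathcal L_V$ is the Lie derivative. By \eqref{eq:flat} it decays, so it vanishes. Thus $u=\nabla\phi$. Adding a function of $\tau$ to $\phi$, we arrange \eqref{eq:pot}. Then $\phi$ is a $G$-invariant non-decaying solution of \eqref{eq:wave}.

Expand $\phi$ in spherical harmonics. By irreducibility, there is no invariant linear form, and every invariant symmetric matrix is scalar. So the degrees $1$ and $2$ are absent. Lemma \ref{lem:spec} excludes the degrees $m\geq3$, and leaves at most three dimensions in degree $0$. One of these is $\phi=e^{\omega\tau}$, which gives $u=\vs=0$. Therefore $\dim\cE_k\leq1+2$.
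\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}(b)]
Enlarge $K$ so that Lemma \ref{lem:decay} applies in $H^{k-1}(B_2)$, with $k-1>\frac d2+1$. Constants in $\lesssim$ may now depend on $d$ and $k$. We identify $W-\bar W$ with $f=(u,\vs,\theta)$.

\emph{Modulation.} Suppose that $\|W-\bar W\|_{H^k(B_3)}=\delta$ is small. The map $\fg\mapsto\Pi(\fg W-\bar W)$ is $C^1$ near the identity. Its derivative is close to an isomorphism onto $\cE$. So there is $\fg$ with
\begin{equation}\label{eq:mod}
\Pi(\fg W-\bar W)=0,\qquad |\fg-1|+\|\fg W-\bar W\|_{H^k(B_2)}\lesssim\delta .
\end{equation}

\emph{One step.} Solve \eqref{eq:ss} with data $\fg W$ on $[0,\tau_0]\times B_2$. We symmetrize by giving $u$ the weight $\Theta^{-2}$. By the usual product estimates, the nonlinear terms add at most a constant times $\|f\|_k^3$ to the right side of \eqref{eq:LY}. So \eqref{eq:LY} remains valid for small $f$, with $-\frac32$ in place of $-2$. For small $\delta$, the solution therefore exists and $\|f\|_k\leq C_{\tau_0}\delta$.

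The nonlinearity is bounded in $H^{k-1}$ by a constant times $\|f\|_k^2$. By Duhamel's formula and Lemma \ref{lem:decay}, there is $\chi\in(0,\frac12)$ such that
\[
\|f(\tau)\|_{k-1}\lesssim e^{-\chi\tau}\delta+C_{\tau_0}\delta^2,
\]
with implicit constant independent of $\tau_0$. Inserting this in \eqref{eq:LY} gives the same bound for $\|f(\tau)\|_k$.

By \eqref{eq:flat}, a ball whose radius grows linearly from $2c_0$ to $3c_0$ during $[\tau_0-2,\tau_0]$ is outflow. So the same bound holds in $H^k(B_3)$ at time $\tau_0$. Fix $\tau_0$ large and then take $\delta$ small. We obtain
\[
\|W(\tau_0)-\bar W\|_{H^k(B_3)}\leq\delta/2 .
\]

\emph{Iteration.} Repeat these two operations. The $j$-th group element satisfies $|\fg^{(j)}-1|\lesssim2^{-j}\delta$, so the product of these elements converges. Undoing the rescalings, the pieces join to form one smooth solution of \eqref{eq:euler}.

Up to constant factors and relative errors $\lesssim2^{-j}\delta$, the $j$-th piece has length scale $e^{-j\tau_0}$ and duration $e^{-j\tau_0/\beta}$. The durations sum to $1+T$, with $|T|\lesssim\delta$. The coordinates used on the $j$-th piece thus differ from the self-similar coordinates centered at $(T,0)$ by a fixed rescaling close to the identity, up to errors $\lesssim2^{-j}\delta$.

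Hence the pieces cover $\mathcal A$. The solution stays close to $\bar W$ there, and it converges exponentially to a rescaling of $\bar W$. The outflow property follows from \eqref{eq:flat}, and the density bound from $\rho=(\beta(T-t)^{\beta-1}C)^\ell\Theta^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Extend $\bar W$ from $B_3$ to smooth radial isentropic data with positive density which are constant outside a compact set. Theorem \ref{thm:2} applies to a neighborhood of these data in each of the classes considered. Since $\mathcal A$ is outflow, it lies in the domain of dependence of the data and contains the causal past of $(T,0)$. The solution is smooth in $\mathcal A$, and $\rho\to\infty$ at $(T,0)$. So this point is a classical implosion.
\end{proof}

\begin{remark}\label{rem:m2}
Some symmetry is needed for this profile. The operator $\cN$ is analytic in $(\mu,\epsilon,m\epsilon)$. So for bounded $m$, its simple characteristic value near $2$ is an affine function of $m$, up to $O(\epsilon^2)$. Time translation gives $\mu=2-\omega$ for $m=0$, and space translation gives $\mu=2$ for $m=1$. Hence the harmonics of degree $2$ carry the eigenvalue $\lambda=\omega+O(d^{-2})>0$. Without symmetry, the profile is therefore linearly unstable, at a rate of order $1/d$.
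\end{remark}

\end{document}
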